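\documentclass[12pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{metaq}{Meta-question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\Dh}{\widehat{\Delta}}
\newcommand{\cA}{\mathcal A}

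\title[Gasch\"utz's lemma for 2-orbifold groups]{Gasch\"utz's lemma for 2-orbifold groups and the profinite classification of their extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when two epimorphisms from the profinite completion of a cocompact Fuchsian group onto a profinite group differ by an automorphism. This classifies, up to profinite isomorphism, the extensions of such a group with kernel $\Z^n$ and arbitrary action. It also classifies, up to kernel-preserving profinite isomorphism, the extensions whose kernel has centreless completion. We deduce that rigid projective surfaces with the same algebraic fundamental group need not be Galois conjugate, that a Kodaira fibration can have the same finite quotients as a surface bundle whose group is not K\"ahler, and that profinite isomorphism of surface bundles over surfaces is undecidable.
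\end{abstract}

\maketitle

\section{Introduction}

The profinite completion $\widehat G$ of a finitely generated group records its finite quotients, and the study of profinite rigidity asks how much of $G$ survives in this record. Extensions of $2$-orbifold groups are a basic test case. They include the fundamental groups of Seifert fibre spaces, of bundles over surfaces with aspherical fibre, and of many algebraic surfaces.

\begin{metaq}
Let $\Delta$ be a $2$-orbifold group. When do two extensions $1\to N\to G_i\to\Delta\to1$ have isomorphic profinite completions?
\end{metaq}

Hempel \cite{Hem} and Wilkes \cite{Wil} answered this for closed orientable Seifert fibre spaces. Piwek \cite{P1} treated central extensions with kernel $\Z^n$ by turning the question into one about orbits of matrices. Ma and Wang \cite{MW} obtained related results for geometric Seifert $4$-manifolds. In all these cases $\Delta$ acts on the kernel through a finite group.

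For a general action one needs the orbits of $\Aut(\Dh)$ on epimorphisms from $\Dh$ to a profinite group. For a \emph{free} profinite group there is a single orbit, by Gasch\"utz's lemma \cite[\S7]{Lub}, and Piwek \cite{P2} used this to construct non-rigid extensions with free quotient. We find the orbits for $2$-orbifold groups.

\subsection*{Original results}

Throughout, $\Delta$ is the fundamental group of a closed orientable hyperbolic $2$-orbifold:
\[
\Delta=\langle x_1,y_1,\dots,x_h,y_h,a_1,\dots,a_m\mid r(x,y,a),\ a_1^{p_1},\dots,a_m^{p_m}\rangle,
\]
where $r(x,y,a)=\prod_i[x_i,y_i]\cdot a_1\cdots a_m$ and $[x,y]=xyx^{-1}y^{-1}$. For $m=0$ we write $S_h$ for $\Delta$. Homomorphisms of profinite groups are continuous.

\begin{definition}\label{def:hom}
Let $\varphi,\psi\colon\Dh\to Q$ be homomorphisms to a profinite group. Let $\kappa\in\Zh^\times$ and $g=(g_1,\dots,g_m)\in Q^m$, and let $\sigma$ be a permutation with $p_{\sigma(j)}=p_j$ for all $j$. We call $\psi$ \emph{homologous to $\varphi$ via $(\kappa,\sigma,g)$} if the following hold.
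\begin{enumerate}
\item[(H1)] $\psi(a_j)=g_j\,\varphi(a_{\sigma(j)})^\kappa g_j^{-1}$ for all $j$.
\item[(H2)] In any profinite central extension of $Q$, let $X_i,Y_i,A_j$ lift $\varphi(x_i),\varphi(y_i),\varphi(a_j)$, let $X'_i,Y'_i$ lift $\psi(x_i),\psi(y_i)$, and put $A'_j=g_jA_{\sigma(j)}^\kappa g_j^{-1}$. Then
$r(X',Y',A')=r(X,Y,A)^\kappa$.
\end{enumerate}
\end{definition}

For $m=0$ this says that $[\psi]=\kappa[\varphi]$, where $[\varphi]\in H_2(Q;\Zh)$ is the image of the fundamental class. For $h=0$, (H2) compares the Fried--Serre lifting invariants (see \cite{Ser90}).

\begin{thmx}\label{A}
Let $\varphi,\psi\colon\Dh\to Q$ be epimorphisms onto a profinite group. Then $\psi=\varphi\circ\alpha$ for some $\alpha\in\Aut(\Dh)$ if and only if $\psi$ is homologous to $\varphi$.

In particular, for a surface group this happens exactly when $[\psi]\in\Zh^\times[\varphi]$.
\end{thmx}

For finite $Q$, invariants of this kind classify the orbits of the mapping class group once the genus is large compared with $Q$ \cite{DT,CLP}. Theorem~\ref{A} needs no such assumption, and this is what allows $Q$ to be infinite. The proof combines the counting argument behind Gasch\"utz's lemma with a character formula. For $m=0$ that formula is due to Turaev \cite{Tur}.

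An extension with finitely generated kernel $N$ has a \emph{monodromy} $\Dh\to\Out(\widehat N)$, which we regard as an epimorphism onto its image. If $N=\Z^n$, it also has \emph{Seifert invariants} $v_0,\dots,v_m\in\Z^n$, the values of the relators on lifts of the generators. These define a class $e=[v_0;v_1,\dots,v_m]$ in an abelian group described in Section~\ref{sec:ext}. An isomorphism of completions is \emph{fibred} if it carries one copy of $\widehat N$ onto the other.

\begin{thmx}\label{B}
Let $1\to N\to G_i\to\Delta\to1$, for $i=1,2$, be extensions with $N$ finitely generated and with monodromies $\varphi_i$.
\begin{enumerate}
\item Suppose that $\widehat N$ is centreless. There is a fibred isomorphism $\widehat G_1\cong\widehat G_2$ if and only if, for some $\Phi\in\Out(\widehat N)$, the map $\Phi\varphi_1\Phi^{-1}$ has the same image as $\varphi_2$ and is homologous to it.
\item Suppose that $N=\Z^n$, and let $v_0,\dots,v_m$ be Seifert invariants of $G_2$. Then $\widehat G_1\cong\widehat G_2$ if and only if, for some $\Phi\in\GL_n(\Zh)$, the map $\Phi\varphi_1\Phi^{-1}$ has the same image as $\varphi_2$ and is homologous to it via a triple $(\kappa,\sigma,g)$ such that
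\[
\Phi\, e(G_1)=[v_0;\,g_1v_{\sigma(1)},\dots,g_mv_{\sigma(m)}].
\]
\end{enumerate}
\end{thmx}

For the trivial action, part (2) is the profinite half of the matrix correspondence of \cite{P1}. Lemma~\ref{lem:fibred} gives conditions under which the word `fibred' can be dropped from part (1).

We give three applications. The classical source of non-isomorphic varieties with isomorphic algebraic fundamental groups is conjugation by $\Aut(\C)$ \cite{Ser64,BCG}. Hughes, Llosa Isenrich, Py, Stover and Vidussi \cite[\S1]{HLPSV} ask whether it is the only source among rigid varieties isogenous to a product of curves. It is not.

\begin{thmx}\label{C}
There are Beauville surfaces $X$ and $X'$ with $\widehat{\pi_1X}\cong\widehat{\pi_1X'}$ such that $X'$ is not isomorphic to any $\Aut(\C)$-conjugate of $X$.
\end{thmx}

Below, a \emph{surface bundle} is an oriented bundle whose fibre and base are closed surfaces of genus at least $2$. It is a \emph{Kodaira fibration} if it is a non-isotrivial holomorphic submersion from a projective surface to a curve.

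\begin{thmx}\label{D}
\begin{enumerate}
\item Consider surface bundles of fibre genus at least $5$ whose monodromy maps onto the mapping class group. Two of them have profinitely isomorphic fundamental groups if and only if they have the same fibre genus, the same base genus and the same signature up to sign.
\item For each $g\ge5$ there are a Kodaira fibration $X$ and infinitely many surface bundles $E$, all of fibre genus $g$, such that $\widehat{\pi_1E}\cong\widehat{\pi_1X}$, the groups $\pi_1E$ are pairwise non-isomorphic, and none of them is the fundamental group of a compact K\"ahler manifold.
\end{enumerate}
\end{thmx}

Du, Hao and Zhu \cite{DHZ} recently used arithmetic lattices to show that being K\"ahler is not a profinite property. Part (2) shows that this failure already occurs among closed aspherical $4$-manifolds whose groups are good in the sense of Serre.

\begin{thmx}\label{E}
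There is no algorithm that takes two surface bundles, with monodromies given as words in Dehn twists, and decides whether their fundamental groups have isomorphic profinite completions.
\end{thmx}

For finitely presented residually finite groups in general, this undecidability is due to Bridson and Wilton \cite{BW14}.

\subsection*{Structure of this article}

Section~\ref{sec:back} collects background. Section~\ref{sec:gas} proves Theorem~\ref{A}, and Section~\ref{sec:ext} deduces Theorem~\ref{B}. The applications occupy Section~\ref{sec:app}.

\section{Background}\label{sec:back}

\subsection{Profinite completions and extensions}

The group $\Delta$ is good. Hence, for any extension with finitely generated kernel $N$, the sequence $1\to\widehat N\to\widehat G\to\Dh\to1$ is exact, and $G$ is residually finite if $N$ is. If $N$ is a surface group or a product of surface groups, then $G$ is good. For these facts see \cite{GJZ}. Goodness also gives $H_2(\Dh;\Zh)\cong\Zh$.

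We use three further results.
\begin{itemize}
\item Every finite subgroup of $\Dh$ is conjugate into $\Delta$ \cite[Theorem 5.1]{BCR}.
\item Every $\alpha\in\Aut(\Dh)$ satisfies
\begin{equation}\label{eq:cone}
\alpha(a_j)=g_j\,a_{\sigma(j)}^{k_j}\,g_j^{-1}
\end{equation}
for some $g_j\in\Dh$, some exponents $k_j$, and a permutation $\sigma$ with $p_{\sigma(j)}=p_j$ \cite[\S2.2.3]{P1}.
\item For $h\ge2$ the group $\widehat S_h$ is centreless, and each non-trivial finitely generated closed normal subgroup of it is open \cite[\S1]{MT}.
\end{itemize}

\begin{lemma}\label{lem:fibred}
Let $G_1,G_2$ be extensions of $\Delta_1,\Delta_2$ with finitely generated kernels $N_1,N_2$. Every isomorphism $\widehat G_1\to\widehat G_2$ carries $\widehat N_1$ onto $\widehat N_2$ in each of the following cases.
\begin{enumerate}
\item Both kernels are abelian.
\item Both $\Delta_i$ are surface groups, and each $N_i$ has finite image in $H_1(G_i;\Z)$.
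\item $\Delta_1=\Delta_2=S_h$ and $N_1=N_2=S_g$, with $g<h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image $K$ of $\widehat N_1$ in $\Dh_2$ is closed, normal and finitely generated. It is not open, because it is respectively abelian, of finite image in the abelianisation, or generated by fewer than $2h$ elements. So $K$ meets an open surface subgroup trivially, and is finite. Being normal, it then lies in $\Delta_2$, which has no non-trivial finite normal subgroup. Thus $\widehat N_1$ maps into $\widehat N_2$, and we conclude by symmetry.
\end{proof}

\subsection{Homologous maps}

The truth of (H2) in a given central extension does not depend on the lifts: multiplying $A_j$ by an element $z$ of the kernel multiplies both sides by $z^\kappa$. Pulling back central extensions shows that, for any $f\colon Q\to Q'$, if $\psi$ is homologous to $\varphi$ via $(\kappa,\sigma,g)$, then $f\psi$ is homologous to $f\varphi$ via $(\kappa,\sigma,f(g))$.

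Suppose that $m=0$. Up to a sign convention, $r(X,Y)$ is the value of the class of the central extension on $[\varphi]$. Extensions with finite cyclic kernel separate the elements of $H_2(Q;\Zh)$, so (H2) is equivalent to $[\psi]=\kappa[\varphi]$.

\section{Gasch\"utz's lemma for 2-orbifold groups}\label{sec:gas}

\subsection{Automorphisms}

The first lemma is a form of a calculation of Wilkes \cite{Wil}.

\begin{lemma}\label{lem:aut}
Let $\alpha\in\Aut(\Dh)$ satisfy \eqref{eq:cone}. Then there is $\kappa\in\Zh^\times$ with $\kappa\equiv k_j\pmod{p_j}$ for all $j$, such that $\alpha$ is homologous to the identity via $(\kappa,\sigma,g)$.
\end{lemma}

\begin{proof}
Let $F$ be the free profinite group on the $x_i,y_i,a_j$, let $R=\ker(F\to\Dh)$, and let $D=F/\overline{[R,F]}$. The kernel $Z$ of $D\to\Dh$ is central. It is generated as a $\Zh$-module by $r_0=r(x,y,a)$ and the elements $r_j=a_j^{p_j}$. Lift $\alpha(x_i),\alpha(y_i)$ to $X'_i,Y'_i\in D$. Then
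\[
\prod_i[X_i',Y_i']\prod_jg_ja_{\sigma(j)}^{k_j}g_j^{-1}=r_0^\kappa\prod_jr_{\sigma(j)}^{\mu_j}
\]
for some $\kappa,\mu_j\in\Zh$. Projecting to $F^{\rm ab}$ gives $k_j=\kappa+p_j\mu_j$. Put $A'_j=g_ja_{\sigma(j)}^\kappa g_j^{-1}$. Cancelling the central factors gives $r(X',Y',A')=r_0^\kappa$, which is (H2) in $D$. Since $D$ maps over $\Dh$ to every central extension, (H2) holds in all of them.

It remains to see that $\kappa$ is a unit. The endomorphism $(x,y,a)\mapsto(X',Y',A')$ of $D$ covers $\alpha$. It sends $r_0$ to $r_0^\kappa$ and $r_j$ to $r_{\sigma(j)}^\kappa$. By Hopf's formula, $H_2(\Dh;\Zh)=\ker(Z\to F^{\rm ab})$. This kernel consists of the elements $r_0^t\prod r_j^{t_j}$ with $t+p_jt_j=0$ for all $j$, and these equations force $t_{\sigma(j)}=t_j$. So the automorphism $\alpha_*$ of $H_2(\Dh;\Zh)\cong\Zh$ is multiplication by $\kappa$.
\end{proof}

\subsection{Counting lifts}

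Let $\pi\colon E\to Q$ be an epimorphism of finite groups with kernel $K$, and let $\varphi\colon\Dh\to Q$ be an epimorphism. Let $\cA_j\subseteq\pi^{-1}(\varphi(a_j))$ be subsets invariant under conjugation by $K$. A \emph{$(\varphi,\cA)$-tuple} is a tuple $(X,Y,A)$ in $E$ with
\[
\pi(X_i)=\varphi(x_i),\qquad\pi(Y_i)=\varphi(y_i),\qquad A_j\in\cA_j .
\]
For such a tuple $r(X,Y,A)\in K$. Let $L(\varphi,\cA)$ be the number of tuples with $r(X,Y,A)=1$, and let $L^*(\varphi,\cA)$ be the number of these that generate $E$.

\begin{proposition}\label{prop:count}
Let $\psi\colon\Dh\to Q$ be an epimorphism homologous to $\varphi$ via $(\kappa,\sigma,g)$. Lift $g_j$ to $\tilde g_j\in E$ and put
$\cA'_j=\{\tilde g_jA^\kappa\tilde g_j^{-1}:A\in\cA_{\sigma(j)}\}$.
Then
\[
L(\psi,\cA')=L(\varphi,\cA)\qquad\text{and}\qquad L^*(\psi,\cA')=L^*(\varphi,\cA).
\]
\end{proposition}

\begin{proof}
The sets $\cA'_j$ are $K$-invariant and do not depend on the lifts $\tilde g_j$. Expanding the regular character of $K$ gives
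\begin{equation}\label{eq:reg}
L(\varphi,\cA)=\frac1{|K|}\sum_{\theta\in{\rm Irr}(K)}\theta(1)\,s_\theta,
\qquad s_\theta=\sum_{(X,Y,A)}\theta\big(r(X,Y,A)\big),
\end{equation}
where the second sum is over all $(\varphi,\cA)$-tuples. The group $Q$ acts on ${\rm Irr}(K)$.

\emph{Step 1: $s_\theta=0$ unless $Q$ fixes $\theta$.}
Let $e_\theta\in\C K$ be the central idempotent of $\theta$. Say that $u\in\C E$ has \emph{degree} $q\in Q$ if it commutes with $K$ and is supported on $\pi^{-1}(q)$. Then $e_\theta u=ue_\theta=e_{q\theta}u$, so $e_\theta u=0$ unless $q$ fixes $\theta$.

We have $s_\theta=\theta(e_\theta z_1\cdots z_hw_1\cdots w_m)$, where
\[
z_i=\sum_{X_i,Y_i}[X_i,Y_i],\qquad w_j=\sum_{A\in\cA_j}A.
\]
All these factors commute with $e_\theta$. Suppose that $s_\theta\neq0$, so that $e_\theta$ annihilates none of them. Since $w_j$ has degree $\varphi(a_j)$, that element fixes $\theta$.

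Write $s=\varphi(x_i)$ and $t=\varphi(y_i)$. The element $z_i$ has degree $[s,t]$, and
\[
z_i=\sum_Y\Big(\sum_XXYX^{-1}\Big)Y^{-1}=\sum_XX\Big(\sum_YYX^{-1}Y^{-1}\Big).
\]
The inner sums have degrees $sts^{-1}$ and $ts^{-1}t^{-1}$. So $\theta$ is fixed by $[s,t]$, $sts^{-1}$ and $ts^{-1}t^{-1}$, and hence by $s$ and $t$. As $\varphi$ is onto, $Q$ fixes $\theta$.

\emph{Step 2: the invariant characters.}
Let $Q$ fix $\theta$, and let $\rho\colon K\to\GL_d(\C)$ afford $\theta$. Let $\tilde E$ be the group of pairs $(e,T)\in E\times\GL_d(\C)$ such that
\[
T\rho(k)T^{-1}=\rho(eke^{-1})\ \text{ for all }k\in K,\qquad(\det T)^{|K|}=1.
\]
By Schur's lemma, $\tilde E$ is a central extension of $E$ by a finite group $\mu$ of scalars. The pairs $(k,\rho(k))$ form a normal subgroup meeting $\mu$ trivially. The quotient $\tilde Q$ by this subgroup is a central extension of $Q$ by $\mu$, and $\tilde E=E\times_Q\tilde Q$.

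Fix lifts $\tilde x_i,\tilde y_i,\tilde a_j\in\tilde Q$ of $\varphi(x_i),\varphi(y_i),\varphi(a_j)$, and put $\lambda=r(\tilde x,\tilde y,\tilde a)\in\mu$. Each entry $X_i$, $Y_i$, $A_j$ of a $(\varphi,\cA)$-tuple has a unique lift to $\tilde E$ lying over $\tilde x_i$, $\tilde y_i$, $\tilde a_j$ respectively. Write $T(X_i),T(Y_i),T(A_j)$ for the matrices of these lifts. If $r(X,Y,A)=k$, then the relator takes the value $(k,\lambda\rho(k))$ on the lifts. Therefore
\[
\theta\big(r(X,Y,A)\big)=\lambda^{-1}\tr\Big(\prod_i[T(X_i),T(Y_i)]\prod_jT(A_j)\Big).
\]
For any matrix $B$, Schur orthogonality gives
\[
\sum_k\rho(k)B\rho(k)^{-1}=\frac{|K|\tr B}{d}\,I,\qquad
\sum_k\tr(\rho(k)B)\rho(k)^{-1}=\frac{|K|}{d}\,B.
\]
We have $T(kX_i)=\rho(k)T(X_i)$, and likewise for $Y_i$. Summing first over $X_i$ and then over $Y_i$, we get
\[
\sum_{X_i,Y_i}[T(X_i),T(Y_i)]=\frac{|K|}{d}\sum_{Y_i}\tr(T(Y_i))\,T(Y_i)^{-1}=\frac{|K|^2}{d^2}\,I.
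\]
The matrix $\sum_{A\in\cA_j}T(A)$ commutes with $\rho(K)$, so it is the scalar $t_j=d^{-1}\sum_{A\in\cA_j}\tr T(A)$. Hence
\begin{equation}\label{eq:s}
s_\theta=|K|^{2h}\,d^{1-2h}\,\lambda^{-1}\,t_1\cdots t_m .
\end{equation}

\emph{Step 3: comparison.}
Repeat Step 2 for $(\psi,\cA')$, using the lifts $g_j\tilde a_{\sigma(j)}^\kappa g_j^{-1}\in\tilde Q$ of $\psi(a_j)$. By (H2), $\lambda$ is replaced by $\lambda^\kappa$. The lifts to $\tilde E$ of the elements of $\cA'_j$ are the conjugates, by one fixed element, of the $\kappa$-th powers of the lifts of the elements of $\cA_{\sigma(j)}$.

Let $\gamma$ be the automorphism of $\Q^{\rm ab}$ raising each root of unity to the power $\kappa$. Then $\tr(T^\kappa)=\gamma(\tr T)$ for matrices of finite order, so $t_j$ is replaced by $\gamma(t_{\sigma(j)})$. By \eqref{eq:reg} and \eqref{eq:s}, $L(\psi,\cA')=\gamma(L(\varphi,\cA))$. This equals $L(\varphi,\cA)$, because that number is an integer.

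\emph{Step 4: generating tuples.}
Every tuple generates a subgroup $H\le E$ with $\pi(H)=Q$. So $L(\varphi,\cA)$ is the sum, over these $H$, of the numbers $L^*(\varphi,\cA\cap H)$ computed for $H\to Q$. The same holds for $(\psi,\cA')$. Choosing the $\tilde g_j$ in $H$ shows that $(\cA\cap H)'=\cA'\cap H$. By induction on $|E|$, the terms with $H\ne E$ agree. Hence so do the terms with $H=E$.
\end{proof}

\subsection{Constructing the automorphism}

\begin{proposition}\label{prop:strong}
Let $\varphi,\psi\colon\Dh\to Q$ be epimorphisms, with $\psi$ homologous to $\varphi$ via $(\kappa,\sigma,g)$. Then there are $\alpha\in\Aut(\Dh)$ and $\hat g_j\in\varphi^{-1}(g_j)$ such that
\[
\psi=\varphi\circ\alpha\qquad\text{and}\qquad\alpha(a_j)=\hat g_j\,a_{\sigma(j)}^\kappa\,\hat g_j^{-1}.
\]
\end{proposition}

\begin{proof}
Let $U$ be an open normal subgroup of $\Dh$. Put $E=\Dh/U$, and let $\pi\colon E\to Q/\varphi(U)$ be induced by $\varphi$. Write $\varphi_U,\psi_U$ for the maps to $Q/\varphi(U)$, and let $\cA_j$ be the $\ker\pi$-conjugacy class of $a_jU$. The images in $E$ of the generators of $\Delta$ show that $L^*(\varphi_U,\cA)>0$. By Proposition~\ref{prop:count}, $L^*(\psi_U,\cA')>0$.

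The elements of $\cA'_j$ have order dividing $p_j$. So we obtain an epimorphism $\alpha_U\colon\Dh\to E$ lifting $\psi_U$, together with elements $\hat g_{j,U}\in E$ lifting $g_j\varphi(U)$ that conjugate $a_{\sigma(j)}^\kappa U$ to $\alpha_U(a_j)$.

The sets of all such data are finite and non-empty, and they form an inverse system as $U$ varies. A point of the limit gives the elements $\hat g_j$ and a surjective endomorphism $\alpha$ of $\Dh$. Since $\bigcap_U\varphi(U)=1$, we have $\varphi\alpha=\psi$ and $\varphi(\hat g_j)=g_j$. Finitely generated profinite groups are Hopfian, so $\alpha$ is an automorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
One direction is Proposition~\ref{prop:strong}. For the other, apply Lemma~\ref{lem:aut} and compose with $\varphi$.
\end{proof}

\section{Using the lemma to classify extensions}\label{sec:ext}

\subsection{Seifert invariants}

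Let $M=\Zh^n$, and let $\Gamma$ be a profinite extension of $\Dh$ with kernel $M$ and monodromy $\varphi\colon\Dh\twoheadrightarrow Q\le\GL_n(\Zh)$. Let $M_Q=M/IM$ be the module of coinvariants, and put $\nu_j=\sum_{k=0}^{p_j-1}\varphi(a_j)^k$. Define
\[
\mathcal S(\varphi)=\Big(M_Q\oplus\bigoplus_jM^{\varphi(a_j)}\Big)\Big/
\big\langle(\bar u;0,\dots,\nu_ju,\dots,0):u\in M,\ 1\le j\le m\big\rangle ,
\]
where $\nu_ju$ stands in the $j$-th place. Lift the generators of $\Delta$ to $X_i,Y_i,A_j\in\Gamma$, and put
\[
v_0=r(X,Y,A),\qquad v_j=A_j^{p_j},\qquad e(\Gamma)=[v_0;v_1,\dots,v_m]\in\mathcal S(\varphi).
\]
For a discrete extension $G$ we write $e(G)=e(\widehat G)$.

\begin{lemma}\label{lem:seifert}
The class $e(\Gamma)$ does not depend on the lifts. Two extensions with monodromy $\varphi$ are equivalent if and only if they have the same class.
\end{lemma}

\begin{proof}
The extension $\Gamma/IM$ is central. So changing $X_i$ or $Y_i$ does not change the image $\bar v_0\in M_Q$, while replacing $A_j$ by $uA_j$ adds $(\bar u;\nu_ju)$ to $(\bar v_0;v_j)$. Thus $e(\Gamma)$ is an invariant of the equivalence class.

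Suppose that two extensions have the same class. We may choose lifts for which $v_1,\dots,v_m$ agree and the elements $v_0$ agree modulo $IM$. Now multiply the $X_i,Y_i$ by elements of $M$, and conjugate the $A_j$ by elements of $M$. This fixes $v_1,\dots,v_m$ and changes $v_0$ by an arbitrary element of $\sum_s(1-\varphi(s))M$. Here $s$ runs over
\[
P_i(x_iy_ix_i^{-1})P_i^{-1},\qquad P_i(x_iy_ix_i^{-1}y_i^{-1}x_i^{-1})P_i^{-1},\qquad P'_ja_jP_j'^{-1},
\]
where $P_i$ and $P'_j$ are the parts of the word $r$ preceding $[x_i,y_i]$ and $a_j$. The two bracketed words generate $\langle x_i,y_i\rangle$. By induction along $r$, the elements $s$ generate $\Delta$, so the sum is $IM$. We can therefore make the $v_0$ agree too. The two extensions then have the same presentation over $M$, and are equivalent.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

A fibred isomorphism induces an automorphism $\Phi$ of $\widehat N$ and an automorphism $\alpha$ of $\Dh$ such that
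\begin{equation}\label{eq:compat}
\Phi\varphi_1\Phi^{-1}=\varphi_2\circ\alpha .
\end{equation}

(1) Since $\widehat N$ is centreless, $\widehat G_i$ is the pullback of $\Aut(\widehat N)\to\Out(\widehat N)$ along $\varphi_i$. So every pair satisfying \eqref{eq:compat} comes from a fibred isomorphism. Now apply Theorem~\ref{A}.

(2) Every isomorphism is fibred, by Lemma~\ref{lem:fibred}. By Lemma~\ref{lem:seifert}, a pair satisfying \eqref{eq:compat} comes from an isomorphism exactly when $\Phi\,e(G_1)=e(\alpha^*\widehat G_2)$, where $\alpha^*\widehat G_2$ is the pulled-back extension.

Let $\alpha$ be homologous to the identity via $(\kappa',\sigma,\hat g)$, and put $g_j=\varphi_2(\hat g_j)$. To compute $e(\alpha^*\widehat G_2)$, lift $\alpha(a_j)$ to the conjugate of $A_{\sigma(j)}^{\kappa'}$ by a lift of $\hat g_j$. Its $p_j$-th power is $\kappa'g_jv_{\sigma(j)}$. By (H2) in the central extension $\widehat G_2/IM$, the relator $r$ takes the value $\kappa'\bar v_0$. Hence
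\begin{equation}\label{eq:pull}
e(\alpha^*\widehat G_2)=\kappa'\,[v_0;g_1v_{\sigma(1)},\dots,g_mv_{\sigma(m)}].
\end{equation}

Given an isomorphism, Lemma~\ref{lem:aut} provides $(\kappa',\sigma,\hat g)$. Multiplying $\Phi$ by the scalar $\kappa'^{-1}$ preserves \eqref{eq:compat} and gives the stated condition.

Conversely, assume the stated condition. Proposition~\ref{prop:strong} provides $\alpha$ satisfying \eqref{eq:compat} and elements $\hat g_j$ over the given $g_j$. By Lemma~\ref{lem:aut}, $\alpha$ is homologous to the identity via $(\kappa',\sigma,\hat g)$ for some unit $\kappa'$. By \eqref{eq:pull}, the pair $(\kappa'\Phi,\alpha)$ comes from an isomorphism. \qed

\section{Distinguishing 4-manifolds by their finite quotients}\label{sec:app}

\subsection{Beauville surfaces}

A Beauville surface is a quotient $(C_1\times C_2)/T$ by a free diagonal action of a finite group, where each $C_i$ has genus at least $2$ and $C_i\to C_i/T\cong\PP^1$ is a $T$-cover branched over three points. Such a surface is rigid, and it determines the product $C_1\times C_2$ together with the group $T$ acting on it \cite{Cat00}.

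\begin{proof}[Proof of Theorem~\ref{C}]
By Everitt's theorem \cite{Eve}, the triangle group $\Delta_2=\Delta(5,5,5)$ maps onto the alternating group $\mathfrak A_n$ for all large $n$. Fix a large prime $n\equiv1\pmod4$ and an epimorphism $\eta\colon\Delta_2\to\mathfrak A_n$. The number $l=(n-3)/2$ is odd.

Form two bicoloured plane trees with $n$ edges, by attaching two paths to each end of a central edge.
\begin{itemize}
\item In $\mathcal T$, the paths at each end have lengths $1$ and $l$. They are placed so that $\mathcal T$ has a half-turn symmetry, which reverses the colours.
\item In $\mathcal T'$, the paths have lengths $1,1$ at one end and $l,l$ at the other. This tree has no colour-reversing automorphism.
\end{itemize}
In either tree, rotating the edges about the black and the white vertices gives two even permutations of cycle type $3\cdot2^{l-1}\cdot1^2$, whose product is an $n$-cycle. They generate a transitive group of prime degree containing a $3$-cycle, which is $\mathfrak A_n$ by Jordan's theorem. So $\mathcal T$ and $\mathcal T'$ define epimorphisms $\varphi,\psi\colon\Delta_1=\Delta(6,6,n)\to\mathfrak A_n$ with torsion-free kernels.

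Number the edges so that $\psi(a_3)=\varphi(a_3)$. The elements $\varphi(a_1)$ and $\varphi(a_2)$ each commute with a transposition. So (H1) holds with $\kappa=1$, $\sigma={\rm id}$ and suitable $g_j\in\mathfrak A_n$.

It suffices to check (H2) in the universal central extension $2.\mathfrak A_n$, where the two sides agree up to sign. We may assume that $\varphi(a_1)=(1\,2)(3\,4)b$, with $b$ even and fixing $1,2,3,4$. Put $c=(1\,3)(2\,4)$. The Klein four-group lifts to a quaternion group, and disjoint even permutations have commuting lifts. So $c$ commutes with $\varphi(a_1)$, but their lifts anticommute. Replacing $g_1$ by $g_1c$ if necessary, we obtain (H2). By Theorem~\ref{A}, $\psi=\varphi\alpha$ for some $\alpha\in\Aut(\Dh_1)$.

Let $C,C',C''$ be the curves uniformised by the kernels of $\varphi,\psi,\eta$. As $5$ is coprime to $6n$, both
\[
X=(C\times C'')/\mathfrak A_n\qquad\text{and}\qquad X'=(C'\times C'')/\mathfrak A_n
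\]
are Beauville surfaces. The group $\pi_1X$ is the fibre product of $\varphi$ and $\eta$. It has finite index in $\Delta_1\times\Delta_2$, so its completion is the corresponding fibre product in $\Dh_1\times\Dh_2$. The same holds for $X'$ with $\psi$ in place of $\varphi$. Thus $\alpha\times{\rm id}$ restricts to an isomorphism $\widehat{\pi_1X'}\to\widehat{\pi_1X}$.

Consider the following property: on the factor with branching type $(6,6,n)$, the group $\mathfrak A_n$ is properly contained in its normaliser in the automorphism group of the curve. It depends only on the surface, and is preserved by $\Aut(\C)$.

The surface $X$ has this property. Indeed, the half-turn of $\mathcal T$ is realised by an automorphism of $C/\mathfrak A_{n-1}$ covering the involution of $\PP^1$ that swaps the branch points of order $6$, and this automorphism lifts to the Galois closure $C$.

Suppose that $X'$ had the property. An element of the normaliser outside $\mathfrak A_n$ would induce the same involution of $\PP^1$. All automorphisms of $\mathfrak A_n$ come from the symmetric group, so we could adjust this element by $\mathfrak A_n$ to normalise $\mathfrak A_{n-1}$. It would then descend to $C'/\mathfrak A_{n-1}$ and give a colour-reversing automorphism of $\mathcal T'$, a contradiction.
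\end{proof}

\subsection{Bundles with full monodromy}

Let $\Mod_g\le\Out(S_g)$ be the mapping class group. A surface bundle is determined by a homomorphism $S_h\to\Mod_g$, and its \emph{class} is the image of the fundamental class of the base. Theorem~\ref{B}(1) has the following consequence.
\begin{quote}
$(*)$ Let two homomorphisms $S_h\to\Mod_g$ take values in a subgroup $H$. Suppose that both images are dense in the closure of $H$ in $\Out(\widehat S_g)$, and that the two classes in $H_2(H;\Z)$ agree up to sign. Then the two bundle groups have isomorphic profinite completions.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{D}(1)]
For $g\ge5$ we have $H_2(\Mod_g;\Z)\cong\Z$ \cite{Har}, and the signature is a non-zero homomorphism on this group \cite{Mey}. So the `if' direction follows from $(*)$.

Conversely, an isomorphism of completions is fibred by Lemma~\ref{lem:fibred}(2). Abelianising kernel and quotient shows that the genera agree.

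For a surface bundle $E\to B$, consider the diagonal $\delta\colon E\to W=E\times_BE$. Let $\beta\in H^2(W;\Z/k)$ be Poincar\'e dual to $\delta_*[E]$. Then $\delta^*\beta$ is the reduction of the Euler class $\epsilon$ of the vertical tangent bundle. Since $p_1(E)=\epsilon^2$, the signature theorem gives
\[
\langle(\delta^*\beta)^2,[E]\rangle\equiv3\,{\rm sign}(E)\pmod k .
\]
The manifolds $E$ and $W$ are aspherical with good groups, and $\widehat{\pi_1W}=\widehat{\pi_1E}\times_{\widehat{\pi_1B}}\widehat{\pi_1E}$. So a fibred isomorphism induces isomorphisms of the $\Z/k$-cohomology rings of $E$ and of $W$, commuting with $\delta^*$. These preserve evaluation on $[E]$ and $[W]$ up to units. Hence they preserve $\beta$, and then $3\,{\rm sign}(E)$ modulo $k$, up to units. As this holds for every $k$, the signatures agree up to sign.
\end{proof}

\subsection{Non-K\"ahler bundles}

Fix $g\ge5$, and let $\Gamma(3)\le\Sp_{2g}(\Z)$ be the principal congruence subgroup of level $3$. It is torsion-free. We first construct infinitely many subgroups with a common closure.

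\begin{proposition}\label{prop:thin}
There are a finitely generated Zariski-dense subgroup $\Lambda\le\Gamma(3)$ and an element $w\in\Gamma(3)$ such that the groups $\Lambda_k=\langle\Lambda,w^k\rangle$, for $k\ge1$, satisfy the following.
\begin{enumerate}
\item $\Lambda$ and all the $\Lambda_k$ have the same closure in $\Sp_{2g}(\Zh)$, and it is open.
\item The map $H_2(\Lambda;\Q)\to H_2(\Sp_{2g}(\Z);\Q)$ is non-zero.
\item Each $\GL_{2g}(\Z)$-conjugacy class contains only finitely many $\Lambda_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A surface subgroup.}
Let $D$ be the quaternion division algebra over $\Q$ with $\mathbf i^2=-1$, $\mathbf j^2=3$ and $\mathbf{ij}=-\mathbf{ji}$. The form $\omega(x,y)={\rm trd}(\mathbf i\bar xy)$ is symplectic and is invariant under left multiplication by the norm-one group $D^1$. Identify the standard symplectic space $\Q^{2g}$ with an orthogonal sum $D\oplus W$, and let $D^1$ act trivially on $W$.

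The group $\Gamma_0=D^1\cap\Gamma(3)$ is a torsion-free cocompact lattice in $D^1(\R)=\SL_2(\R)$, and has no non-trivial unipotent elements. Identify $D_\R$ with $M_2(\R)$ so that $\mathbf i$ is the standard symplectic matrix $J$. Then $\omega(x,y)=\tr(x^TJy)$, so $D_\R$ is a sum of two copies of the standard symplectic plane. The first Chern class in $H^2(\Sp_{2g}(\Z);\Q)$ therefore restricts on $\Gamma_0$ to $\pm2$ times the Euler class of that plane, which is non-zero. So (2) holds for any $\Lambda$ containing a finite-index subgroup of $\Gamma_0$.

\emph{Unipotent elements.}
Write $v_D$ for the component in $D_\R$ of $v\in\R^{2g}$. In $\PP(\R^{2g})$ define
\[
P_0=\{[v]:v\in D_\R,\ \det v=0\}\ \subseteq\ R_0=\{[v]:\det v_D=0\}.
\]
If $\det v_D\neq0$ and $\gamma\to\infty$ in $\Gamma_0$, then $\|\gamma v_D\|\to\infty$, while $\det(\gamma v_D)$ and the component in $W_\R$ stay constant. Thus $\gamma[v]$ approaches $P_0$, uniformly on compact sets disjoint from $R_0$.

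Choose $w_1,w_2\in W$ with $\omega(w_1,w_2)=-\omega(1,\mathbf i)$. Then $e=1+w_1$ and $f=\mathbf i+w_2$ span a real isotropic plane $L$. Its projection to $D_\R$ is $\langle1,\mathbf i\rangle$, and $L^\perp\cap D_\R=\langle\mathbf j,\mathbf{ij}\rangle$. The determinant is definite on both of these planes. Hence
\begin{equation}\label{eq:pos}
\PP(L)\cap R_0=\emptyset,\qquad\PP(L^\perp)\cap P_0=\emptyset .
\end{equation}
These conditions are open in $L$. The map $N(v)=\omega(e,v)e+\omega(f,v)f$ lies in $\mathfrak{sp}_{2g}(\Q)$. It has square zero, image $L$ and kernel $L^\perp$.

Let $s=\dim\Sp_{2g}$. Choose $\gamma_1,\dots,\gamma_{s+1}\in\Sp_{2g}(\Q)$ such that the planes $L_i=\gamma_iL$ satisfy \eqref{eq:pos}, such that $L_j\cap L_i^\perp=0$ for $i\ne j$, and such that the elements $\gamma_iN\gamma_i^{-1}$ with $i\le s$ span $\mathfrak{sp}_{2g}$. This is possible because the first condition holds near the identity, the other two are non-empty Zariski-open conditions (the Lie algebra is simple), and rational points are dense.

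Let $N_i$ be a positive integer multiple of $\gamma_iN\gamma_i^{-1}$ with $u_i=1+N_i\in\Gamma(3)$. Put $\Gamma_i=\langle u_i\rangle$, $P_i=\PP(L_i)$ and $R_i=\PP(L_i^\perp)$. As $|k|\to\infty$, the point $u_i^k[v]=[v+kN_iv]$ approaches $P_i$, uniformly on compact sets disjoint from $R_i$.

\emph{Ping-pong.}
For $0\le i,j\le s+1$ we have $P_i\subseteq R_i$, and $P_j\cap R_i=\emptyset$ when $j\neq i$. Choose disjoint compact neighbourhoods $U_i$ of the $P_i$ with $U_j\cap R_i=\emptyset$ for $j\ne i$. The groups $\Gamma_i$ are residually finite. After replacing each by a finite-index subgroup, and each $N_i$ by the corresponding multiple, we have
\[
\gamma U_j\subseteq{\rm int}\,U_i\qquad\text{for all }1\ne\gamma\in\Gamma_i\text{ and }j\ne i.
\]

Let $\gamma$ be a cyclically reduced word of length at least $2$ in the $\Gamma_i$, beginning in $\Gamma_i$. Then $\gamma U_i\subseteq{\rm int}\,U_i$. Projective space is connected, so there is a point $v\in U_i\setminus\gamma U_i$. The forward iterates of $v$ lie in the compact set $\gamma U_i\subseteq{\rm int}\,U_i$, and its backward iterates lie outside $U_i$. Under a unipotent matrix, the forward and backward iterates of a point have the same limit, since the orbit of a vector is polynomial. So $\gamma$ is not unipotent, and in particular $\gamma\ne1$. Thus the $\Gamma_i$ generate their free product, and each of its unipotent elements is conjugate into a factor.

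\emph{Conclusion.}
Put $\Lambda=\Gamma_0*\dots*\Gamma_s$. It is Zariski dense because $N_1,\dots,N_s$ span the Lie algebra. By strong approximation \cite{MVW}, its closure in $\Sp_{2g}(\Zh)$ is open. Let $w$ be a positive power of $u_{s+1}$ lying in this closure. Then (1) holds.

Let $c(B)$ denote the greatest common divisor of the entries of an integer matrix $B$. Let $u$ run over the unipotent elements of $\Lambda_k=\Lambda*\langle w^k\rangle$ that are not proper powers in $\Lambda_k$. The numbers $c(u-1)$ form the set $\{c(N_1),\dots,c(N_s),k\,c(w-1)\}$. This set is invariant under conjugation by $\GL_{2g}(\Z)$, which proves (3).
\end{proof}

The next statement is a finiteness result in the style of Arakelov and Faltings.

\begin{proposition}\label{prop:kahler}
Fix $h\ge2$. Up to conjugacy in $\GL_{2g}(\Z)$, only finitely many Zariski-dense subgroups of $\Gamma(3)$ arise as the image of the action on $H_1(S_g;\Z)$ of an extension $1\to S_g\to G\to S_h\to1$ with $G$ a K\"ahler group.
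\end{proposition}

\begin{proof}
Let $G=\pi_1Y$ with $Y$ compact K\"ahler. The kernel of $G\to S_h$ is finitely generated. By Catanese's theorem \cite[Theorem 2.23]{Py}, this map is therefore induced by a holomorphic fibration $f\colon Y\to B$ onto a curve of genus $h$, with connected fibres and no multiple fibres. The fundamental group of a smooth fibre maps onto the kernel $S_g$.

Let $B^\circ$ be the set of regular values of $f$. On $B^\circ$, the irreducible local system $\mathbb V=H^1(S_g;\C)$ then embeds in $R^1f_*\C$, which is a polarised variation of Hodge structure of weight one. By Deligne \cite[Proposition 1.13]{Del}, $\mathbb V$ underlies a polarisable complex variation, unique up to renumbering, and its tensor product with some constant non-zero Hodge structure is a summand of $R^1f_*\C$.

So $\mathbb V$ has at most two Hodge components, and they are adjacent. It has exactly two, because its monodromy is not unitary. By uniqueness, complex conjugation swaps them. By irreducibility, the polarisation comes from a real multiple of the intersection form. Thus $H^1(S_g;\Z)$ carries a variation of weight one, polarised by the intersection form or its negative. The sign can be changed by an element of $\GL_{2g}(\Z)$.

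We obtain a holomorphic map from $B^\circ$ to $\mathsf A=\Gamma(3)\backslash\mathfrak H_g$ with the given monodromy, where $\mathfrak H_g$ is the Siegel space. The local monodromies at the punctures are trivial and $\mathfrak H_g$ is a bounded convex domain, so the map extends to $B$. The Hodge line bundle is ample on the Satake compactification of $\mathsf A$. By the Arakelov inequality \cite{Fal,Del}, its degree on $B$ is bounded in terms of $g$ and $h$.

Curves of genus $h$ with a morphism of bounded degree to $\mathsf A$ are parametrised by a scheme of finite type, namely an open part of a relative Hom scheme over the Hilbert scheme of tricanonical curves. This scheme has finitely many connected components. On each of them the image of the fundamental group in $\Gamma(3)$ is constant up to conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}(2)]
Let $\Gamma$ be the intersection of $\Sp_{2g}(\Z)$ with the closure of $\Lambda$. It has finite index. Let $H_0\le H_k\le H$ be the preimages in $\Mod_g$ of $\Lambda\le\Lambda_k\le\Gamma$, and let $\mathcal I$ be the Torelli group.

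\emph{Density.}
By the congruence subgroup property \cite{BMS}, $\Lambda_k$ maps onto every finite quotient of $\Gamma$. Since $\mathcal I\le H_k$, the group $H_k$ maps onto every finite quotient of $H$. So $H_k$ and $H$ have the same closure in $\Out(\widehat S_g)$. By Johnson \cite{Joh}, $\mathcal I$ is finitely generated. Hence every $H_k$ is generated by $t$ elements, with $t$ independent of $k$.

\emph{A homology class.}
Johnson \cite{Joh} also showed that $H_1(\mathcal I;\Q)$ is a non-trivial irreducible algebraic representation of $\Sp_{2g}$. Its $\Lambda$-coinvariants therefore vanish, and by the five-term sequence $H_2(H_0;\Q)\to H_2(\Lambda;\Q)$ is onto. By Proposition~\ref{prop:thin}(2), some $z\in H_2(H_0;\Z)$ has non-zero image in $H_2(H;\Q)$. This image spans $H_2(H;\Q)$, which is one-dimensional by Putman's theorem \cite{Put} on finite-index subgroups containing $\mathcal I$.

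\emph{The Kodaira fibration.}
The moduli space of genus $g$ curves without automorphisms has fundamental group $\Mod_g$. Its complement in the Satake compactification of $\mathcal M_g$ has codimension at least $2$. So a general linear section of dimension one is a complete smooth curve in this space. By the quasi-projective Lefschetz theorem \cite[Part II, \S1.2]{GM}, its fundamental group maps onto $\Mod_g$. Passing to a finite unramified cover, we get a Kodaira fibration over a curve $C$ with monodromy group $H$. Let $c\in H_2(H;\Z)$ be its class.

Choose integers $a\ge2$ and $b$ with $ac=bz$ in $H_2(H;\Z)$. Represent $bz$ by a homomorphism $\xi\colon S_{h_0}\to H_0$. Let $B\to C$ be a cyclic cover of degree $a$, totally ramified over so many points that the genus $h$ of $B$ exceeds both $g$ and $h_0+t$. Total ramification makes $\pi_1B\to\pi_1C$ surjective. So the pulled-back Kodaira fibration $X\to B$ has monodromy group $H$ and class $ac$.

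\emph{The bundles.}
Define $\varphi_k\colon S_h\to H_k$ as follows. On the first $h_0$ handles use $\xi$. On the next $t$ handles send the $x_i$ to generators of $H_k$ and the $y_i$ to $1$. Send all remaining generators to $1$. Then $\varphi_k$ is onto $H_k$, and its class in $H_2(H;\Z)$ is $bz=ac$. By $(*)$, the corresponding bundle $E_k$ satisfies $\widehat{\pi_1E_k}\cong\widehat{\pi_1X}$.

By Propositions~\ref{prop:thin}(3) and~\ref{prop:kahler}, only finitely many of the groups $\pi_1E_k$ are K\"ahler. An isomorphism $\pi_1E_k\cong\pi_1E_{k'}$ preserves the fibre groups, by Lemma~\ref{lem:fibred}(3) and the residual finiteness of $S_h$. It therefore makes $\Lambda_k$ and $\Lambda_{k'}$ conjugate in $\GL_{2g}(\Z)$. So each isomorphism type occurs for only finitely many $k$, and a subsequence of the $E_k$ is as required.
\end{proof}

\subsection{Undecidability}

We use the fibre product construction of Mihailova, together with the theorem of Bridson and Wilton \cite{BW15} that no algorithm decides whether a finitely presented group has a non-trivial finite quotient.

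\begin{proof}[Proof of Theorem~\ref{E}]
Let $\Pi=\langle b_1,\dots,b_k\mid\rho_1,\dots,\rho_l\rangle$, with $k\ge2$. We can decide whether $\Pi$ is perfect, and if it is not then it has a non-trivial finite quotient. So assume that $\Pi$ is perfect. Let $F$ be the free group on the $b_i$, and let $P\le F\times F$ be generated by the elements $(b_i,b_i)$ and $(\rho_j,1)$. This is the group of pairs whose entries are equal in $\Pi$.

Cut a surface of genus $g=2k$ into two one-holed surfaces of genus $k$. Collapsing the separating curve gives a map $S_g\to S_k*S_k$. On each half, pushing the boundary around the loop $x_i$ in a suitable direction gives a mapping class that induces conjugation by $x_i$ on $S_k$. It is an explicit word in two Dehn twists. Sending $(b_i,1)$ and $(1,b_i)$ to these classes on the two halves defines a homomorphism $\iota\colon F\times F\to\Mod_g$.

Let $h=2k+l+1$. Define $\varphi_1,\varphi_2\colon S_h\to\Mod_g$ by sending every $y_i$ to $1$, and sending the $x_i$ to the given generators of $\iota(P)$ and of $\iota(F\times F)$ respectively, padded with the identity. Both maps factor through a free group, so both classes vanish. Let $G_1,G_2$ be the bundle groups, and let $Q_1\le Q_2$ be the closures of the images in $\Out(\widehat S_g)$.

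Suppose that $\Pi$ has no non-trivial finite quotient. Then the normal closure of the $\rho_j$ is dense in $\widehat F$, so $P$ is dense in $\widehat F\times\widehat F$. Hence $Q_1=Q_2$, and $\widehat G_1\cong\widehat G_2$ by $(*)$.

Otherwise $\Pi$ has a non-abelian finite simple quotient $T$. Let $\theta\colon F\to T$ be the resulting map. Define $f\colon S_g\to S_k*S_k\to T$ by $x_i\mapsto\theta(b_i)$ and $y_i\mapsto1$ on each factor. Composing $f$ with $\iota(u,v)$ conjugates it by $\theta(u)$ on the first factor and by $\theta(v)$ on the second. Since $T$ is centreless, the result is conjugate to $f$ exactly when $\theta(u)=\theta(v)$. So the stabiliser of the conjugacy class of $f$ is an open subgroup of $\Out(\widehat S_g)$ that contains $Q_1$ but not $Q_2$.

A closed subgroup of a profinite group is never conjugate to a proper subgroup of itself, as one sees by comparing orders in a finite quotient. Since $h>g$, Lemma~\ref{lem:fibred}(3) and Theorem~\ref{B}(1) give $\widehat G_1\not\cong\widehat G_2$.

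The construction is effective. An algorithm as in the statement would therefore decide whether $\Pi$ has a non-trivial finite quotient, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ ($n\ge3$) and $Sp_{2n}$ ($n\ge2$)}, Publ. Math. IH\'ES 33 (1967).

\bibitem{BCG} I. Bauer, F. Catanese and F. Grunewald, \emph{Faithful actions of the absolute Galois group on connected components of moduli spaces}, Invent. Math. 199 (2015).

\bibitem{BCR} M. R. Bridson, M. D. E. Conder and A. W. Reid, \emph{Determining Fuchsian groups by their finite quotients}, Israel J. Math. 214 (2016).

\bibitem{BW14} M. R. Bridson and H. Wilton, \emph{The isomorphism problem for profinite completions of residually finite groups}, arXiv:1401.2790.

\bibitem{BW15} M. R. Bridson and H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. 202 (2015).

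\bibitem{Cat00} F. Catanese, \emph{Fibred surfaces, varieties isogenous to a product and related moduli spaces}, Amer. J. Math. 122 (2000).

\bibitem{CLP} F. Catanese, M. L\"onne and F. Perroni, \emph{Genus stabilization for the components of moduli spaces of curves with symmetries}, Algebr. Geom. 3 (2016).

\bibitem{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67, 1987.

\bibitem{DHZ} Y. Du, F. Hao and K. Zhu, \emph{Profinite non-rigidity of arithmetic lattices and the K\"ahler property}, arXiv:2609.31523.

\bibitem{DT} N. M. Dunfield and W. P. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. 166 (2006).

\bibitem{Eve} B. Everitt, \emph{Alternating quotients of Fuchsian groups}, J. Algebra 223 (2000).

\bibitem{Fal} G. Faltings, \emph{Arakelov's theorem for abelian varieties}, Invent. Math. 73 (1983).

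\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{GJZ} F. Grunewald, A. Jaikin-Zapirain and P. A. Zalesskii, \emph{Cohomological goodness and the profinite completion of Bianchi groups}, Duke Math. J. 144 (2008).

\bibitem{Har} J. Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. 72 (1983).

\bibitem{Hem} J. Hempel, \emph{Some 3-manifold groups with the same finite quotients}, arXiv:1409.3509.

\bibitem{HLPSV} S. Hughes, C. Llosa Isenrich, P. Py, M. Stover and S. Vidussi, \emph{Profinite rigidity of K\"ahler groups: Riemann surfaces and subdirect products}, arXiv:2501.13761.

\bibitem{Joh} D. Johnson, \emph{The structure of the Torelli group I}, Ann. of Math. 118 (1983); \emph{III}, Topology 24 (1985).

\bibitem{Lub} A. Lubotzky, \emph{Dynamics of $\Aut(F_n)$ actions on group presentations and representations}, arXiv:1109.0155.

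\bibitem{MW} J. Ma and Z. Wang, \emph{On profinite rigidity of 4-dimensional Seifert manifolds}, arXiv:2304.01808.

\bibitem{MVW} C. R. Matthews, L. N. Vaserstein and B. Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. 48 (1984).

\bibitem{Mey} W. Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. 201 (1973).

\bibitem{MT} S. Mochizuki and A. Tamagawa, \emph{The algebraic and anabelian geometry of configuration spaces}, Hokkaido Math. J. 37 (2008).

\bibitem{P1} P. Piwek, \emph{Profinite rigidity properties of central extensions of 2-orbifold groups}, arXiv:2304.01105.

\bibitem{P2} P. Piwek, \emph{Lack of profinite rigidity among extensions with free quotient}, arXiv:2311.18079.

\bibitem{Put} A. Putman, \emph{The second rational homology group of the moduli space of curves with level structures}, Adv. Math. 229 (2012).

\bibitem{Py} P. Py, \emph{Lectures on K\"ahler groups}, Princeton University Press, 2025.

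\bibitem{Ser64} J.-P. Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris 258 (1964).

\bibitem{Ser90} J.-P. Serre, \emph{Rel\`evements dans $\tilde{\mathfrak A}_n$}, C. R. Acad. Sci. Paris 311 (1990).

\bibitem{Tur} V. Turaev, \emph{On certain enumeration problems in two-dimensional topology}, arXiv:0804.1489.

\bibitem{Wil} G. Wilkes, \emph{Profinite rigidity for Seifert fibre spaces}, Geom. Dedicata 188 (2017).

\end{thebibliography}

\end{document}
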